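\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{thm}
\def\A{\mathrm{A}}
\def\D{\mathrm{D}}
\def\a{\mathfrak{a}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\C{\mathcal{C}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\La{\Lambda}
\def\add{\operatorname{\mathsf{add}}}
\def\cm{\operatorname{\mathsf{CM}}}
\def\cmz{\operatorname{\mathsf{CM}_0}}
\def\cmp{\operatorname{\mathsf{CM}_+}}
\def\ind{\operatorname{\mathsf{ind}}}
\def\mod{\operatorname{\mathsf{mod}}}
\def\cok{\operatorname{Cok}}
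\def\e{\operatorname{e}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\gl{\operatorname{gldim}}
\def\height{\operatorname{ht}}
\def\Hom{\operatorname{Hom}}
\def\np{\operatorname{NP}}
\def\pd{\operatorname{pd}}
\def\sing{\operatorname{Sing}}
\def\spec{\operatorname{Spec}}
\def\supp{\operatorname{Supp}}
\def\V{\operatorname{V}}

\begin{document}
\title{Bounded Cohen--Macaulay representation type is countable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C14, 13C60, 16G30, 16G50, 16G60}
\keywords{Brauer--Thrall conjectures, maximal Cohen--Macaulay module, non-isolated singularity, order, representation type, singular locus}
\begin{abstract}
A Cohen--Macaulay local ring has bounded $\cm$-representation type if the multiplicities of its indecomposable maximal Cohen--Macaulay modules are bounded.
We prove that such a ring has countable $\cm$-representation type and a finite singular locus, provided that it admits a canonical module.
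This follows from a dichotomy for complete rings: either there are only countably many indecomposable maximal Cohen--Macaulay modules, or there are infinitely many multiplicities each of which is attained by uncountably many of them.
Nothing is assumed about the dimension, the characteristic, the residue field or the singular locus, and the results hold for noncommutative orders as well.
\end{abstract}
\maketitle

\section{Introduction}

The Brauer--Thrall conjectures describe how the indecomposable modules over a finite-dimensional algebra must behave once there are infinitely many of them.
Their counterparts for maximal Cohen--Macaulay modules go back to the 1980s.
Dieterich \cite{D} and Yoshino \cite{Y1} proved the first one for complete equicharacteristic Cohen--Macaulay isolated singularities with perfect residue field: if the multiplicities of the indecomposable maximal Cohen--Macaulay modules are bounded, then there are only finitely many such modules.
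The theorem of Smal{\o} \cite{S}, which turns one infinite family of modules of a fixed size into families of arbitrarily large size, has likewise been transferred to isolated singularities; see \cite[Chapter 15]{LW}.

Both statements break down when the singularity is not isolated.
The hypersurfaces of type $(\A_\infty)$ and $(\D_\infty)$ have infinitely many indecomposable maximal Cohen--Macaulay modules, all of bounded multiplicity.
These modules are, however, countable in number \cite{BGS}.
Leuschke and Wiegand \cite{LW1,LW2} classified the complete equicharacteristic rings of bounded $\cm$-representation type among hypersurfaces and in dimension one, under restrictions on the residue field, and every ring on their lists turned out to have countable $\cm$-representation type.
This coincidence, which is pointed out in \cite[Chapter 17]{LW}, was obtained by comparing classifications.
It raises the question of what the first Brauer--Thrall theorem should say for an arbitrary singularity.

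\begin{ques}\label{main}
Does a Cohen--Macaulay local ring of bounded $\cm$-representation type have countable $\cm$-representation type?
\end{ques}

We answer this question affirmatively for every ring with a canonical module, and in particular for every complete ring.
The proof uses no classification, and it applies without change to orders.

We now describe the results, section by section.
Section \ref{pre} fixes notation, and Section \ref{que} recalls what is known and formulates the questions to be answered.
Below, $R$ is a Cohen--Macaulay local ring with a canonical module, and $\La$ is an $R$-order, that is, a module-finite $R$-algebra which is maximal Cohen--Macaulay over $R$.
The statements are of interest already for $\La=R$.

Our starting point is the work of Kobayashi, Lyle and Takahashi \cite{KLT}.
They single out the modules that are not locally free on the punctured spectrum, and control them through prime ideals.
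A singular prime is read off from the annihilator of a Tor module of indecomposable summands, and modules over a localization are brought back to $R$ by maximal Cohen--Macaulay approximations.
They use this to pass from the number of modules to the number of singular primes.
In Section \ref{sin} we show that the same method also measures size.
For a suitable family of curves in the singular locus, a summand that detects a curve has multiplicity at least proportional to that of the curve.

\begin{thm}[Theorem \ref{two}]
Let $R$ be complete, and suppose that the singular locus of $\La$ has dimension at least two.
Then for every integer $b$ there are uncountably many nonisomorphic indecomposable maximal Cohen--Macaulay $\La$-modules of multiplicity greater than $b$.
\end{thm}

The classical proofs for isolated singularities rest on almost split sequences, which do not exist at modules that are not locally free on the punctured spectrum.
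In Section \ref{tru} we replace them with the observation that the reductions of the maximal Cohen--Macaulay modules modulo a power of the maximal ideal form a functorially finite subcategory over an artin algebra.
In Section \ref{det} we prove that a module whose nonfree locus is a curve is determined by one such reduction together with its localizations along the curve.
This leads to our main result, a version of Smal{\o}'s theorem valid for all singularities.

\begin{thm}[Theorem \ref{dich}]
Let $R$ be complete.
Then exactly one of the following holds.
\begin{enumerate}[\rm(1)]
\item
The order $\La$ has countable $\cm$-representation type.
\item
There are infinitely many integers $e$ such that $\La$ has uncountably many nonisomorphic indecomposable maximal Cohen--Macaulay modules of multiplicity $e$.
\end{enumerate}
\end{thm}

Section \ref{bou} removes completeness in the case of bounded type, and settles Question \ref{main}.

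\begin{thm}[Theorem \ref{bdd} and Corollary \ref{loc}]
Suppose that $\La$ has bounded $\cm$-representation type.
\begin{enumerate}[\rm(1)]
\item
The order $\La$ has countable $\cm$-representation type.
\item
The completion of $\La$ has bounded $\cm$-representation type.
\item
The singular locus of $\La$ is a finite set of dimension at most one.
\item
If $\La=R$, then $R_\p$ has finite $\cm$-representation type for every nonmaximal prime ideal $\p$.
\end{enumerate}
\end{thm}

The converse of (1) is false for finite residue fields, and we do not address it for uncountable ones; see Remark \ref{sharp}.

\section{Preliminaries}\label{pre}

This section collects notation and two lemmas that are used throughout.

\begin{conv}
We denote by $(R,\m,k)$ a commutative noetherian Cohen--Macaulay local ring of dimension $d$ with a canonical module $\omega$, and by $\La$ an $R$-order.
Modules are finitely generated left modules, and $\ell$ is length over $R$.
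Subcategories are full and closed under isomorphism.
Finite sets count as countable.
\end{conv}

Note that $\La_\p$ is an $R_\p$-order (possibly zero) for each $\p\in\spec R$, that the completion $\widehat\La$ is an $\widehat R$-order, and that $\La/x\La$ is an $R/xR$-order for each $R$-regular element $x\in\m$.

\begin{dfn}\label{basic}
\begin{enumerate}[(1)]
\item
We write $\cm(\La)$ for the subcategory of $\mod\La$ formed by the modules that are maximal Cohen--Macaulay over $R$, the zero module included.
For $X\in\cm(\La)$, let $\nu(X)$ and $\e(X)$ be the minimal number of generators and the multiplicity of $X$ as an $R$-module.
Recall that
$$
\nu(X)\le\e(X)\le\nu(X)\e(R).
$$
\item
The {\em nonprojective locus} $\np(X)$ of a $\La$-module $X$ is the set of $\p\in\spec R$ such that $X_\p$ is not $\La_\p$-projective.
Take an exact sequence $0\to K\to P\to X\to0$ with $P$ projective, and let $\a(X)\subseteq R$ be the annihilator of its class in $\Ext^1_\La(X,K)$.
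Then $\np(X)=\V(\a(X))$.
Multiplication on $X$ by an element of $\a(X)$ factors through $P$, so $\a(X)$ kills $\Ext^i_\La(X,-)$ for all $i>0$.
\item
The {\em singular locus} $\sing\La$ is the union of the sets $\np(X)$ with $X\in\cm(\La)$.
By Lemma \ref{app}(4) below, it is the usual singular locus when $\La=R$.
Its dimension is the supremum of $\dim R/\p$ over $\p\in\sing\La$.
\item
As in \cite{KLT}, we let $\cmz(\La)$ consist of the $X\in\cm(\La)$ with $\np(X)\subseteq\{\m\}$, and $\cmp(\La)$ of the remaining ones.
\item
For a subcategory $\X$, we denote by $\ind\X$ the set of isomorphism classes of its indecomposable objects, and by $\add\X$ the subcategory of direct summands of finite direct sums of its objects.
A map $X\to M$ with $X\in\X$ is a {\em right $\X$-approximation} if every map from an object of $\X$ to $M$ factors through it.
Left approximations are defined dually, and $\X$ is {\em functorially finite} if every module has approximations on both sides.
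\end{enumerate}
\end{dfn}

The first lemma is a standard length computation.

\begin{lem}\label{len}
Let $E$ be an $R$-module and $x\in\m$ an element such that $E/xE$ has finite length.
Put
$$
\chi(x,E)=\sum_{\q\in\supp E\setminus\{\m\}}\ell_{R_\q}(E_\q)\,\ell(R/(\q+(x))).
$$
\begin{enumerate}[\rm(1)]
\item
One has $\ell(E/x^jE)=j\chi(x,E)+\ell(0:_Ex^j)$ for all $j\ge1$.
\item
One has $\ell(E'/xE')\le\ell(E/xE)$ for every submodule $E'$ of $E$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dim E\le1$, and $x$ lies in no nonmaximal prime of $\supp E$.
The functions $\ell(E/x^jE)-\ell(0:_Ex^j)$ and $j\chi(x,E)$ are additive on short exact sequences of such modules, and they agree on $k$ and on $R/\q$.
A prime filtration gives (1).
Both summands in (1) can only decrease on passing to a submodule, which gives (2).
\end{proof}

Put $(-)^\dag=\Hom_R(-,\omega)$.
This is an exact duality between $\cm(\La)$ and $\cm(\La^{\rm op})$.
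We denote by $\omega_\La$ the dual of the right module $\La$.
In the next lemma, (1) is due to Auslander and Buchweitz \cite{AB} and the argument for (2) to Holm \cite{Ho}, while (3) is the localization argument of \cite[Theorem 2.1]{HL} and \cite[Theorem 4.4]{KLT}.

\begin{lem}\label{app}
Let $M$ be a $\La$-module and $\p\in\spec R$.
\begin{enumerate}[\rm(1)]
\item
There is an exact sequence $0\to Y\to X\to M\to0$ in which $X\in\cm(\La)$ and $Y$ has a finite resolution by modules in $\add\omega_\La$.
For any such sequence, $\Ext^1_\La(\cm(\La),Y)=0$, and hence $X\to M$ is a right $\cm(\La)$-approximation.
\item
The module $M$ has a left $\cm(\La)$-approximation.
\item
Every module in $\cm(\La_\p)$ is a direct summand of $X_\p$ for some $X\in\cm(\La)$.
\item
One has $\p\notin\sing\La$ if and only if $\gl\La_\p\le\height\p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $X'\in\cm(\La)$.
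Dualizing a surjection from a free module onto $X'^\dag$ embeds $X'$ in a sum of copies of $\omega_\La$, with cokernel in $\cm(\La)$.
Every module has a finite resolution by modules in $\cm(\La)$, so \cite[Theorem 1.1]{AB} provides the sequence.
The vanishing follows from $\Ext^i_\La(X',\omega_\La)\cong\Ext^i_R(X',\omega)=0$ for $i>0$.

(2) For $X'\in\cm(\La)$ there is a natural isomorphism $\Hom_\La(M,X')\cong\Hom_{\La^{\rm op}}(X'^\dag,M^\dag)$.
Under it, a right $\cm(\La^{\rm op})$-approximation $Z\to M^\dag$ corresponds to a left $\cm(\La)$-approximation $M\to Z^\dag$.

(3) Write the given module as $M_\p$, and localize the sequence in (1).
The result splits, by the vanishing in (1) applied to $\La_\p$.

(4) Put $h=\height\p$.
If $\p\notin\sing\La$, then all modules in $\cm(\La_\p)$ are projective by (3), and these include all $h$th syzygies.
Conversely, let $0\ne N\in\cm(\La_\p)$.
The quotient of $N$ by a system of parameters of $R_\p$ has projective dimension $\pd N+h$.
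So $N$ is projective if $\gl\La_\p\le h$.
\end{proof}

\section{Questions on bounded and countable type}\label{que}

Here we define the representation types under discussion, and break Question \ref{main} into more specific ones.

\begin{dfn}
We say that $\La$ has {\em finite} (resp. {\em countable}) {\em $\cm$-representation type} if $\ind\cm(\La)$ is a finite (resp. countable) set.
We say that its $\cm$-representation type is
\begin{enumerate}[(1)]
\item
{\em bounded} if there is an integer $b$ with $\e(X)\le b$ for all $X\in\ind\cm(\La)$;
\item
{\em almost bounded} if there is an integer $b$ with $\e(X)\le b$ for all but countably many $X\in\ind\cm(\La)$;
\item
{\em strongly unbounded} if there are infinitely many integers $e$ such that $\e(X)=e$ for infinitely many $X\in\ind\cm(\La)$.
\end{enumerate}
\end{dfn}

Almost bounded type is an auxiliary notion, which covers both bounded and countable type.
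It fails precisely when infinitely many multiplicities are each attained uncountably often.

Huneke and Leuschke \cite{HL} proved that a complete ring of countable $\cm$-representation type has a singular locus of dimension at most one.
By \cite[Theorems 4.2 and 4.4]{KLT}, if $\ind\cmp(R)$ is finite, then $\sing R$ is finite and $R_\p$ has finite $\cm$-representation type for all $\p\ne\m$.
These arguments count modules, and so they do not apply under a hypothesis on multiplicities.

\begin{ques}\label{q1}
Let $R$ have bounded $\cm$-representation type.
Is $\sing R$ of dimension at most one?
Does $R_\p$ have finite $\cm$-representation type for all $\p\ne\m$?
\end{ques}

For equicharacteristic rings of dimension one with infinite residue field, bounded type ascends to the completion by \cite{LW2}, where partial results in higher dimension are also given.
For the ascent of finite and countable type, see \cite{DKLO}.

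\begin{ques}\label{q2}
If $R$ has bounded $\cm$-representation type, does $\widehat R$ have it too?
\end{ques}

Isolated singularities of uncountable type have recently been studied from the functorial point of view by Hiramatsu and Yoshino \cite{HY}.
For non-isolated singularities, the hypersurfaces $(\A_\infty)$ and $(\D_\infty)$ show that a countable family need not give rise to larger modules, and further surfaces of countable type were found by Burban and Drozd \cite{BD}.
Thus the following is the natural form of Smal{\o}'s theorem in general.

\begin{ques}\label{q3}
Let $R$ be complete and not of countable $\cm$-representation type.
Is its type strongly unbounded?
\end{ques}

All three questions have affirmative answers.
Question \ref{q3} is answered in Section \ref{det}, and the other two in Section \ref{bou}.

\section{The dimension and finiteness of the singular locus}\label{sin}

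The theorem below is a quantitative counterpart of \cite[Theorem 4.2]{KLT}.
As in that result, primes are recovered from a homological functor evaluated at indecomposable summands.
The modules we use are matrix versions of the extensions by which Takahashi \cite{T} cuts down nonfree loci.

\begin{thm}\label{two}
Let $R$ be complete, and suppose that $\dim\sing\La\ge2$.
Then for every integer $b$ there are uncountably many $Z\in\ind\cmp(\La)$ with $\e(Z)>b$.
\end{thm}

\begin{proof}
Nonprojective loci are closed, so we can choose $X\in\cm(\La)$ and $\p\in\np(X)$ with $\dim R/\p=2$.
Fix an exact sequence
$$
\xi:0\to K\to P\xrightarrow{\pi}X\to0
$$
with $P$ projective, and elements $x,y\in\m$ that form a system of parameters of $R/\p$.
Let $W$ be the quotient of $K/\p K$ by its $R/\p$-torsion submodule.
Then $x$ is regular on $W$.
Put
$$
T(-)=\Ext^1_\La(-,W),\qquad c=\e(\La)\,\ell(W/(x,y^2)W).
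$$
All values of $T$ are killed by $\p$.

\setcounter{claim}{0}
\begin{claim}\label{c1}
One has $\supp T(X)=\V(\p)$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that $T(X)_\p=0$.
As $W_\p=K_\p/\p K_\p$, the natural map $K_\p\to K_\p/\p K_\p$ extends to $P_\p$, and then lifts to a map $P_\p\to K_\p$.
The restriction of this map to $K_\p$ is the identity modulo $\p$, hence an automorphism.
Thus $\xi_\p$ splits, contrary to $\p\in\np(X)$.
\renewcommand{\qedsymbol}{$\square$}
\end{proof}

\begin{claim}\label{c2}
If $Z\in\cm(\La)$ satisfies $y^2T(Z)\subseteq xT(Z)$, then $\ell(T(Z)/xT(Z))\le c\e(Z)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $K'$ be the kernel of a surjection $\La^{\oplus\nu(Z)}\to Z$.
It belongs to $\cm(\La)$, so $\nu(K')\le\e(K')\le\e(\La)\e(Z)$.
The module $T(Z)/xT(Z)$ embeds in $\Ext^1_\La(Z,W/xW)$, which is a quotient of $\Hom_\La(K',W/xW)$.
The latter is an $R$-submodule of $C=(W/xW)^{\oplus\nu(K')}$.
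Hence $T(Z)/xT(Z)$ is a quotient of a submodule $C'$ of $C$, and by assumption even of $C'/y^2C'$.
Lemma \ref{len}(2) yields
$$
\ell(T(Z)/xT(Z))\le\ell(C/y^2C)=\nu(K')\,\ell(W/(x,y^2)W)\le c\e(Z).
$$
\renewcommand{\qedsymbol}{$\square$}
\end{proof}

Now take an integer $n\ge1$ and a unit $u\in R$.
Let $\theta$ be the companion matrix of the polynomial $t^n-ux$, and put
$$
\phi=y-x\theta,\qquad f=\det\phi=y^n-ux^{n+1}.
$$
Pulling back $\xi^{\oplus n}$ along the endomorphism $\phi$ of $X^{\oplus n}$, we obtain an exact sequence
$$
\eta:0\to K^{\oplus n}\to M\to X^{\oplus n}\to0,\qquad
M=\{(v,w)\in X^{\oplus n}\oplus P^{\oplus n}\mid\phi v=\pi^{\oplus n}(w)\}.
$$
The module $M$ is in $\cm(\La)$.
Since $\theta$ commutes with $\phi$, it acts on $M$ by $(v,w)\mapsto(\theta v,\theta w)$, compatibly with its action on the ends of $\eta$.

\begin{claim}\label{c3}
One has $\supp T(M)=\V(\p+(f))$ and $y^2T(M)\subseteq xT(M)$.
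\end{claim}

\begin{proof}[Proof of Claim]
The connecting maps of $\eta$ are those of $\xi^{\oplus n}$ followed by $\phi^*$.
For $\xi$, the map $\Hom_\La(K,W)\to\Ext^1_\La(X,W)$ is surjective and the map $\Ext^1_\La(K,W)\to\Ext^2_\La(X,W)$ is bijective.
So there is an exact sequence
$$
0\to\cok\bigl(\phi^*\text{ on }T(X)^{\oplus n}\bigr)\to T(M)\to\operatorname{Ker}\bigl(\phi^*\text{ on }\Ext^2_\La(X,W)^{\oplus n}\bigr)\to0,
$$
which is compatible with $\theta$.
Both ends are killed by $\p$ and by $f$.
The left end is the tensor product of $T(X)$ with the cokernel of a square matrix of determinant $f$, so its support is $\V(\p)\cap\V(f)$ by Claim \ref{c1}.
This proves the first assertion.
As $\phi$ acts as zero on both ends, $\phi^2=y^2-x(2y\theta-x\theta^2)$ acts as zero on $T(M)$.
This proves the second.
\renewcommand{\qedsymbol}{$\square$}
\end{proof}

The elements $x,f$ form a system of parameters of $R/\p$.
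Hence $R/(\p+(f))$ has dimension one, and we can pick a prime $\q\supseteq\p+(f)$ with $\dim R/\q=1$.
Note that $x\notin\q$.
By Claim \ref{c3}, the module $M$ has an indecomposable direct summand $Z$ with $T(Z)_\q\ne0$.
Then $Z\in\cmp(\La)$, the prime $\q$ is minimal in $\supp T(Z)$, and $y^2T(Z)\subseteq xT(Z)$.

The ring $D=R/\q$ is a complete local domain of dimension one, so its integral closure $\overline D$ is a discrete valuation ring that is finite over $D$.
Let $\operatorname{ord}$ be the normalized valuation.
The relation $y^n=ux^{n+1}$ gives $n\operatorname{ord}(y)=(n+1)\operatorname{ord}(x)$, so that $n$ divides the positive integer $\operatorname{ord}(x)$.
Using Lemma \ref{len}(1) and Claim \ref{c2}, we get
$$
n\le\ell(\overline D/x\overline D)=\ell(D/xD)\le\chi(x,T(Z))\le\ell(T(Z)/xT(Z))\le c\e(Z).
$$
The constant $c$ does not depend on $n$ or $u$.
Fix $n>cb$; then $\e(Z)>b$.

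It remains to vary $u$.
Since $R$ is complete, each of the uncountably many sequences $(\varepsilon_j)_{j\ge1}$ of zeros and ones defines a unit $u=1+\sum_j\varepsilon_jx^j$.
For two different sequences, the corresponding elements $f$ differ by a unit times a power of $x$.
No $\q$ contains $x$, so the corresponding primes $\q$ are different.
For a single module $Z$, the support of $T(Z)$ has only finitely many minimal primes.
Therefore uncountably many isomorphism classes of modules $Z$ occur.
\end{proof}

For $\La=R$ the next lemma is clear, because the singular locus of a complete local ring is closed.

\begin{lem}\label{fin}
Let $R$ be complete.
If $\dim\sing\La\le1$, then $\sing\La$ is a finite set.
\end{lem}

\begin{proof}
Suppose that $\sing\La$ is infinite.
Its closure then has an irreducible component $\V(\p)$ containing infinitely many of its points, and these points are dense in $\V(\p)$.
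We have $\dim R/\p\ge2$, whence $\p\notin\sing\La$ and $\gl\La_\p\le\height\p$ by Lemma \ref{app}(4).

Let $I\subseteq\La$ be the inverse image of the Jacobson radical of $\La_\p$.
Put $\Sigma=\La/I$, and let $S$ be the center of $\Sigma$.
Then $S$ is a module-finite $R/\p$-algebra, and $\Sigma_\p$ is semisimple.
The following statements hold after localizing at $\p$:
\begin{enumerate}[(a)]
\item
a power of $I$ is contained in $\p\La$;
\item
$\pd_\La\Sigma\le\height\p$;
\item
$S$ is regular, and $\Sigma$ is an Azumaya algebra over $S$.
\end{enumerate}
Therefore they hold after inverting a single element $a\in R\setminus\p$; for the regularity in (c) we use that $S$ is excellent.
By density, there is a prime $\q\in\sing\La$ with $\p\subseteq\q$ and $a\notin\q$.

By (a), each simple $\La_\q$-module is a $\Sigma_\q$-module.
By (c), its projective dimension over $\Sigma_\q$ is at most $\gl S_\q\le\height(\q/\p)$.
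By (b), its projective dimension over $\La_\q$ is then at most $\height(\q/\p)+\height\p\le\height\q$.
The global dimension of a module-finite algebra over a local ring is attained on simple modules, so $\gl\La_\q\le\height\q$.
This contradicts Lemma \ref{app}(4).
\end{proof}

Combining Theorem \ref{two} with Lemma \ref{fin}, we obtain the following.

\begin{cor}\label{sing}
Let $R$ be complete.
If $\La$ has almost bounded $\cm$-representation type, then $\sing\La$ is a finite set of dimension at most one.
\end{cor}

\section{Truncations of maximal Cohen--Macaulay modules}\label{tru}

In this section we pass to artin algebras.
The ring $R$ need not be complete.

\begin{dfn}
For $n\ge1$ we define a subcategory of the module category of the artin algebra $\La/\m^n\La$ by
$$
\T_n(\La)=\add\{X/\m^nX\mid X\in\cm(\La)\}.
$$
For $\p\in\spec R$, the category $\T_n(\La_\p)$ is formed with the maximal ideal $\p R_\p$.
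\end{dfn}

The following holds no matter how large the singular locus is.

\begin{lem}\label{ff}
The subcategory $\T_n(\La)$ is functorially finite in $\mod\La/\m^n\La$.
\end{lem}

\begin{proof}
Let $L$ be a $\La/\m^n\La$-module.
If $X\to L$ is a right $\cm(\La)$-approximation, then the induced map $X/\m^nX\to L$ is a right $\T_n(\La)$-approximation.

For the other side, take a presentation $F_1\xrightarrow{\partial}F_0\to L\to0$ by free $\La$-modules, and generators $r_1,\dots,r_s$ of $\m^n$.
Let $M$ be the cokernel of
$$
F_1\to F_0\oplus F_1^{\oplus s},\qquad v\mapsto(\partial v,-r_1v,\dots,-r_sv).
$$
The map $F_0\to M$ sends $\partial F_1$ into $\m^nM$, so it induces a map $\iota:L\to M/\m^nM$.

Consider any map $g:L\to X'/\m^nX'$ with $X'\in\cm(\La)$, and lift it to $h:F_0\to X'$.
The image of $h\partial$ lies in $\m^nX'$ and $F_1$ is free, so $h\partial=\sum_jr_jh_j$ for some $h_j:F_1\to X'$.
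Then $(h,h_1,\dots,h_s)$ induces a map $M\to X'$ whose reduction modulo $\m^n$, composed with $\iota$, is $g$.
Hence, if $M\to X$ is a left $\cm(\La)$-approximation, the composite $L\to M/\m^nM\to X/\m^nX$ is a left $\T_n(\La)$-approximation.
\end{proof}

We use two facts about an artin algebra.
First, every indecomposable module is the source of a left almost split map and the target of a right almost split map \cite[Chapter V]{ARS}.
Second, by the Harada--Sai lemma, a composite of $2^b-1$ nonisomorphisms between indecomposable modules of length at most $b$ is zero \cite[Chapter VI]{ARS}.
The next proposition adapts the arguments of Auslander and of Smal{\o} \cite{S} to subcategories, in the manner of \cite{AS}.

\begin{prop}\label{art}
Let $A$ be an artin algebra, and let $\T=\add\T$ be a functorially finite subcategory of $\mod A$ containing $A$.
Let $b$ be a positive integer.
\begin{enumerate}[\rm(1)]
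\item
If all modules in $\ind\T$ have length at most $b$, then $\ind\T$ is finite.
\item
If all but countably many modules in $\ind\T$ have length at most $b$, then $\ind\T$ is countable.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y\in\ind\T$.
Composing a left almost split map starting at $Y$ with a left $\T$-approximation of its target, we get a map $\lambda_Y:Y\to Y^+$ in $\T$ with two properties.
Its components to the indecomposable summands of $Y^+$ are nonisomorphisms, and every nonisomorphism from $Y$ to an indecomposable object of $\T$ factors through it.
Dually, we get a map $\rho_Y:Y^-\to Y$.

(1) Let $\C_0$ be the set of indecomposable summands of $A$.
Let $\C_{i+1}$ be obtained from $\C_i$ by adding the indecomposable summands of $Y^+$ for all $Y\in\C_i$.
These sets are finite.
Put $h=2^b-1$, and suppose that some $W\in\ind\T$ is not in $\C_h$.
There is a nonzero map $Y_0\to W$ with $Y_0\in\C_0$.
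Factoring successively through the maps $\lambda$, and choosing a suitable component each time, we obtain nonisomorphisms $Y_0\to Y_1\to\cdots\to Y_h\to W$ with $Y_i\in\C_i$ whose composite is nonzero.
This contradicts the Harada--Sai lemma.

(2) Let $\C$ be the smallest subset of $\ind\T$ that contains $\C_0$ and all modules of length greater than $b$, and that contains the indecomposable summands of $Y^+$ whenever it contains $Y$.
Then $\C$ is countable.
Suppose that there is a module $W\in\ind\T\setminus\C$.
Write $W^-=U\oplus V$, where $U\in\add\C$ and $V$ has no summand in $\C$, and write $\rho_W=(u,v)$ accordingly.

We show that $u$ factors through $v$.
Let $\lambda:U\to U^+$ be the direct sum of the maps $\lambda_Y$ over an indecomposable decomposition of $U$, so that $U^+\in\add\C$.
Since $W\notin\C$, we can write $u=u'\lambda$ with $u':U^+\to W$.
For the same reason $u'$ factors through $\rho_W$, say $u'=u\alpha+v\beta$.
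Thus $u(1-\alpha\lambda)=v\beta\lambda$.
The endomorphism $\alpha\lambda$ lies in the radical of $\End_A(U)$, so $u=v\beta\lambda(1-\alpha\lambda)^{-1}$.

It follows that every map $A\to W$ factors through $v$.
A nonzero map $A\to W$ therefore yields a module $W_1\in\ind\T\setminus\C$, a nonisomorphism $W_1\to W$, and a map $A\to W_1$ whose composite to $W$ is nonzero.
Repeating the argument with $W_1$, we obtain arbitrarily long chains $W_h\to\cdots\to W_1\to W$ of nonisomorphisms with nonzero composite.
All these modules lie outside $\C$, so they have length at most $b$.
This again contradicts the Harada--Sai lemma.
\end{proof}

We apply this at all primes simultaneously.

\begin{thm}\label{trunc}
Let $\p\in\spec R$ and $n\ge1$.
\begin{enumerate}[\rm(1)]
\item
If $\e(X)\le b$ for all $X\in\ind\cm(\La)$, then each module in $\ind\T_n(\La_\p)$ is generated over $R_\p$ by at most $b$ elements, and $\ind\T_n(\La_\p)$ is finite.
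\item
If $\La$ has almost bounded $\cm$-representation type, then $\T_n(\La_\p)$ has only countably many isomorphism classes of objects.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y\in\ind\T_n(\La_\p)$.
By Lemma \ref{app}(3) and the Krull--Schmidt theorem for modules of finite length, $Y$ is a direct summand of $X_\p/\p^nX_\p$ for some $X\in\ind\cm(\La)$.
If $\e(X)\le b$, then $Y$ is generated by at most $b$ elements, and its length is at most $b$ times that of $R_\p/\p^nR_\p$.
Each $X$ with $\e(X)>b$ accounts for only finitely many $Y$.
Both assertions now follow from Lemma \ref{ff}, applied to $\La_\p$, and Proposition \ref{art}.
\end{proof}

\section{Finite determinacy and the dichotomy}\label{det}

Our next task is to recover a module from its truncations.
The first two lemmas are versions of the lifting technique of Maranda, Dieterich and Yoshino; see \cite[Chapter 6]{Y} and \cite[Chapter 15]{LW}.
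We give proofs because we need the bounds to depend on only one of the two modules.

\begin{lem}\label{lift}
Let $X$ and $W$ be $\La$-modules.
\begin{enumerate}[\rm(1)]
\item
Let $x\in\m$ be regular on $W$, and let $j>c\ge0$ be integers.
Suppose that $x^c$ kills every element of $\Ext^1_\La(X,W)$ that is killed by $x^j$.
Then for each $g:X\to W/x^jW$ there is a map $X\to W$ that agrees with $g$ modulo $x^{j-c}W$.
\item
Let $\boldsymbol z$ be a $W$-regular sequence in $\m$ such that $X/\boldsymbol zX\cong W/\boldsymbol zW$.
Then every surjection $X\to W$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The maps $x^c$, the identity and the natural surjection form a morphism from $0\to W\xrightarrow{x^j}W\to W/x^jW\to0$ to $0\to W\xrightarrow{x^{j-c}}W\to W/x^{j-c}W\to0$.
The obstruction $\delta\in\Ext^1_\La(X,W)$ to lifting $g$ is killed by $x^j$.
The obstruction to lifting the reduction of $g$ is $x^c\delta$, which is zero.

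(2) The induced map $X/\boldsymbol zX\to W/\boldsymbol zW$ is a surjection between isomorphic noetherian modules, so it is bijective.
As $\boldsymbol z$ is $W$-regular, the kernel $K$ of $X\to W$ satisfies $K/\boldsymbol zK=0$.
Hence $K=0$.
\end{proof}

\begin{lem}\label{det0}
Let $X\in\cmz(\La)$.
There is an integer $n\ge1$ such that every $X'\in\cm(\La)$ with $X'/\m^nX'\cong X/\m^nX$ is isomorphic to $X$.
\end{lem}

\begin{proof}
Choose a system of parameters $y_1,\dots,y_d$ of $R$ in $\a(X)$.
Put $\boldsymbol z=y_1^2,\dots,y_d^2$, and take $n$ with $\m^n\subseteq(\boldsymbol z)$.
For $X'$ as in the statement we have $X/\boldsymbol zX\cong X'/\boldsymbol zX'$, which gives a surjection $g:X\to X'/\boldsymbol zX'$.
For $i=d,d-1,\dots,1$ in turn, apply Lemma \ref{lift}(1) with
$$
W=X'/(y_1^2,\dots,y_{i-1}^2)X',\qquad x=y_i,\qquad j=2,\qquad c=1.
$$
We end up with a map $X\to X'$ that agrees with $g$ modulo $(y_1,\dots,y_d)X'$.
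It is surjective by Nakayama's lemma, and bijective by Lemma \ref{lift}(2).
\end{proof}

Lemma \ref{det0} fails for modules in $\cmp(\La)$.
Over $R=k[\![x,y]\!]/(x^2)$, for instance, the ideal $(x,y^n)$ and the module $(R/xR)^{\oplus2}$ have the same reduction modulo $\m^n$.
In this example the two modules differ at the generic point of the singular locus.
The next result says that nothing else can go wrong.

\begin{prop}\label{det1}
Let $X\in\cm(\La)$ be such that $\dim\np(X)\le1$.
There is an integer $n\ge1$ with the following property.
If $X'\in\cm(\La)$ satisfies
$$
X'/\m^nX'\cong X/\m^nX\qquad\text{and}\qquad X'_\p\cong X_\p\ \text{ for all }\p\in\np(X)\setminus\{\m\},
$$
then $X'\cong X$.
\end{prop}

\begin{proof}
By Lemma \ref{det0} we may assume that $X\in\cmp(\La)$, so that $d>0$.
The set $\np(X)\setminus\{\m\}$ is finite, and we choose an $R$-regular element $x\in\m$ lying in none of its members.
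Put
$$
c=\ell\bigl(\Gamma_\m(\Ext^1_\La(X,X))\bigr)+\ell\bigl(\Gamma_\m(\Ext^2_\La(X,X))\bigr),\qquad j=c+1,
$$
where $\Gamma_\m$ denotes the $\m$-torsion submodule.
No nonmaximal prime containing $x$ belongs to $\np(X)$.
Hence $X/x^jX$ is in $\cmz(\La/x^j\La)$.
Let $n$ be the integer that Lemma \ref{det0} provides for this module over the $R/x^jR$-order $\La/x^j\La$.

Let $X'$ be as in the statement.
By the choice of $n$, there is an isomorphism $X/x^jX\cong X'/x^jX'$.
Put $E^i=\Ext^i_\La(X,X')$ for $i=1,2$.
These modules are supported in $\np(X)$, so Lemma \ref{len} applies to them and $x$.
The exact sequence
$$
0\to E^1/x^jE^1\to\Ext^1_\La(X,X'/x^jX')\to(0:_{E^2}x^j)\to0
$$
gives
\begin{equation}\label{count}
\ell\bigl(\Ext^1_\La(X,X'/x^jX')\bigr)-j\chi(x,E^1)=\ell(0:_{E^1}x^j)+\ell(0:_{E^2}x^j).
\end{equation}
The left-hand side does not change when $X'$ is replaced with $X$.
Indeed, its first term depends only on $X'/x^jX'$, and its second term only on the modules $X'_\p$ with $\p\in\np(X)\setminus\{\m\}$.
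For $X'=X$, the right-hand side of \eqref{count} is at most $c$.
Consequently $\ell(0:_{E^1}x^j)\le c$ for the given $X'$, and so $x^c$ kills $(0:_{E^1}x^j)$.

By Lemma \ref{lift}(1), the surjection $X\to X/x^jX\cong X'/x^jX'$ agrees modulo $xX'$ with a map $X\to X'$.
This map is surjective by Nakayama's lemma, and bijective by Lemma \ref{lift}(2).
\end{proof}

We are ready to prove the main result, which answers Question \ref{q3}.

\begin{thm}\label{dich}
Let $R$ be complete.
If $\La$ has almost bounded $\cm$-representation type, then it has countable $\cm$-representation type.
Equivalently, if $\ind\cm(\La)$ is uncountable, then there are infinitely many integers $e$ such that $\e(X)=e$ for uncountably many $X\in\ind\cm(\La)$.
\end{thm}

\begin{proof}
By Corollary \ref{sing}, we can write $\sing\La\setminus\{\m\}=\{\p_1,\dots,\p_s\}$ with $\dim R/\p_i=1$.
No prime strictly contained in $\p_i$ is singular, so $X_{\p_i}\in\cmz(\La_{\p_i})$ for all $X\in\cm(\La)$.
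By Lemma \ref{det0}, a module in $\cmz(\La_{\p_i})$ is determined up to isomorphism by an integer $n$ and an object of $\T_n(\La_{\p_i})$.
Theorem \ref{trunc}(2) thus shows that $\cmz(\La_{\p_i})$ has only countably many isomorphism classes of objects.

For each isomorphism class $X$ in $\cm(\La)$, choose an integer $n=n(X)$ as in Proposition \ref{det1}, and form the tuple
$$
\bigl(n,\ X/\m^nX,\ X_{\p_1},\dots,X_{\p_s}\bigr)
$$
of an integer and isomorphism classes.
By that proposition, the tuple determines $X$.
By the previous paragraph and Theorem \ref{trunc}(2) for $\p=\m$, there are only countably many such tuples.
\end{proof}

Thus any uncountable family of modules forces strongly unbounded type.
As an example, we get a counterpart for non-isolated singularities of Dieterich's second Brauer--Thrall theorem for hypersurfaces \cite{D}.

\begin{cor}
Let $R$ be a complete hypersurface with a non-isolated singularity, whose coefficient field is uncountable, algebraically closed and of characteristic different from two.
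Unless $R$ is of type $(\A_\infty)$ or $(\D_\infty)$, it has strongly unbounded $\cm$-representation type.
\end{cor}

\begin{proof}
By \cite[Theorem B]{BGS}, the set $\ind\cm(R)$ is uncountable for all such rings other than these two types.
Apply Theorem \ref{dich}.
\end{proof}

\section{Orders of bounded representation type}\label{bou}

In this last section we drop the assumption that $R$ is complete.
We begin with an answer to Question \ref{q2}.
The lifting step in its proof is a form of Guralnick's theorem \cite{G}.

\begin{prop}\label{asc}
If $\La$ has bounded $\cm$-representation type, then so does the completion of $\La_\p$ for every $\p\in\spec R$.
\end{prop}

\begin{proof}
Let $b$ bound the multiplicities in $\ind\cm(\La)$.
Denote by $(R',\m')$ and $\La'$ the completions of $R_\p$ and $\La_\p$, and let $X\in\ind\cm(\La')$.
Put $L_n=X/\m'^nX$.

First we show that $L_n\in\T_n(\La_\p)$.
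Regard $L_n$ as a $\La_\p$-module of finite length, and take a sequence $0\to Y\to Z\to L_n\to0$ over $\La_\p$ as in Lemma \ref{app}(1).
Its completion is a sequence of the same kind over $\La'$.
Hence the natural map $X\to L_n$ lifts to the completion of $Z$.
Reducing modulo $\m'^n$, we see that $L_n$ is a direct summand of $Z/\p^nZ$.

Next we show that $L_n$ is indecomposable for large $n$.
The local ring $\End_{\La'}(X)$ is the inverse limit of the rings $\End_{\La'}(L_n)$, which have finite length over $R'$.
By the Mittag-Leffler property, for large $n$ the rings $\End_{\La'}(L_n)$ and $\End_{\La'}(X)$ have the same image in $\End_{\La'}(L_1)$.
This image is a local ring.
So an idempotent endomorphism of $L_n$ reduces to $0$ or $1$ on $L_1$, and it equals $0$ or $1$ by Nakayama's lemma.

For large $n$, Theorem \ref{trunc}(1) now shows that $L_n$, and therefore $X$, is generated by at most $b$ elements.
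Thus $\e(X)\le b\e(R')$.
\end{proof}

The following theorem answers Question \ref{main} and the first half of Question \ref{q1}.

\begin{thm}\label{bdd}
Suppose that $\La$ has bounded $\cm$-representation type.
Then $\La$ and $\widehat\La$ have countable $\cm$-representation type, and their singular loci are finite sets of dimension at most one.
\end{thm}

\begin{proof}
By Proposition \ref{asc}, the order $\widehat\La$ has bounded type.
The assertions for $\widehat\La$ follow from Theorem \ref{dich} and Corollary \ref{sing}.

Let $X,X'\in\cm(\La)$ have isomorphic completions.
As $\Hom_{\widehat\La}(\widehat X,\widehat{X'})$ is the completion of $\Hom_\La(X,X')$, an isomorphism agrees modulo $\m$ with a map $X\to X'$, which is then surjective.
By symmetry there is also a surjection $X'\to X$, and hence $X\cong X'$.
So $\cm(\La)$ has only countably many isomorphism classes of objects.

Finally, let $\p\in\sing\La$, and choose a minimal prime $\mathfrak P$ of $\p\widehat R$ with $\dim\widehat R/\mathfrak P=\dim R/\p$.
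It lies over $\p$, and it belongs to $\sing\widehat\La$ by faithful flatness of $R_\p\to\widehat R_{\mathfrak P}$.
The assertions on $\sing\La$ follow.
\end{proof}

For the second half of Question \ref{q1} we need the theorem of Dieterich and Yoshino without hypotheses on a coefficient field, since residue fields at nonmaximal primes may be imperfect.
Our methods give a short proof, which does not require a uniform annihilator of Ext modules.

\begin{prop}\label{bt1}
Let $R$ be complete.
If $\La$ has bounded $\cm$-representation type and $\sing\La\subseteq\{\m\}$, then $\La$ has finite $\cm$-representation type.
\end{prop}

\begin{proof}
Suppose that $X_1,X_2,\dots$ are pairwise nonisomorphic indecomposable modules in $\cm(\La)$.
For each $n$, the modules $X_i/\m^nX_i$ have bounded length, so by Theorem \ref{trunc}(1) they fall into finitely many isomorphism classes.
After passing to a diagonal subsequence, we may assume that $X_i/\m^nX_i\cong L_n:=X_n/\m^nX_n$ whenever $i\ge n$.
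Choose isomorphisms $L_{n+1}/\m^nL_{n+1}\cong L_n$, and let $X$ be the inverse limit of the $L_n$.
Since $R$ is complete, $X$ is a finitely generated $\La$-module with $X/\m^nX\cong L_n$ for all $n$.

Let $y_1,\dots,y_d$ be a system of parameters of $R$, and put $J_j=(y_1^j,\dots,y_d^j)$.
For each $j$ and all sufficiently large $i$ we have
$$
\ell(X/J_jX)=\ell(X_i/J_jX_i)=j^d\ell(X_i/J_1X_i)=j^d\ell(X/J_1X).
$$
By Lech's limit formula, the multiplicity of $X$ with respect to $J_1$ equals $\ell(X/J_1X)$.
Hence $X$ belongs to $\cm(\La)=\cmz(\La)$.
Lemma \ref{det0} then gives $X_i\cong X$ for all large $i$, a contradiction.
\end{proof}

\begin{cor}\label{loc}
If $R$ has bounded $\cm$-representation type, then $R_\p$ has finite $\cm$-representation type for every $\p\in\spec R\setminus\{\m\}$.
\end{cor}

\begin{proof}
Take a minimal prime $\mathfrak P$ of $\p\widehat R$; it is not maximal.
Let $R'$ be the completion of $\widehat R_{\mathfrak P}$.
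Applying Proposition \ref{asc} twice, we see that $R'$ has bounded $\cm$-representation type.
By Theorem \ref{bdd}, the excellent local ring $\widehat R_{\mathfrak P}$ is regular on its punctured spectrum, and hence so is $R'$.
Proposition \ref{bt1} shows that $R'$ has finite $\cm$-representation type.
Finite $\cm$-representation type descends along flat local homomorphisms with Cohen--Macaulay closed fiber \cite[Theorem 10.1]{LW}, and $R_\p\to R'$ is flat with artinian closed fiber.
\end{proof}

\begin{rem}\label{sharp}
\begin{enumerate}[(1)]
\item
The hypersurfaces of type $(\A_\infty)$ and $(\D_\infty)$ show that both bounds in Theorem \ref{bdd} are attained: their representation type is infinite, and their singular loci have dimension one.
\item
The converse of Theorem \ref{bdd} fails in general.
If $k$ is finite, then $k[x,y]/(x,y)^2$ has only countably many modules, and the indecomposable ones have unbounded length.
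For complete rings with uncountable residue field, Proposition \ref{bt1} shows that the converse would contain the question of Huneke and Leuschke \cite{HL} of whether an isolated singularity of countable type has finite type.
We make no claim about that question here.
\end{enumerate}
\end{rem}

\end{document}
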